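\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\rot}{\mathrm{rot}}

\begin{document}
\title[Two or infinitely many symmetric periodic orbits]{Two or infinitely many symmetric periodic orbits on real contact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a closed connected contact three-manifold with an anti-contact involution that has fixed points. We prove that the Reeb flow has two or infinitely many symmetric periodic orbits, and that in the first case it has no other periodic orbit. No further hypothesis is needed. The result is deduced from a theorem on Reeb chords: a Legendrian knot has infinitely many geometrically distinct chords unless the flow has exactly two periodic orbits. This answers a question of Colin, Hryniewicz, and Rechtman. The proof uses pseudoholomorphic curves for almost complex structures adapted to a long flow box. We give applications to brake orbits and to the restricted three-body problem.
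\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We ask how many periodic orbits of a three-dimensional Reeb flow are preserved by a time-reversing symmetry. Throughout, $M$ is a closed connected three-manifold with a contact form $\lambda$, contact structure $\xi=\ker\lambda$, and Reeb vector field $R$. An involution $\rho$ with $\rho^*\lambda=-\lambda$ is \emph{anti-contact}, and $(M,\lambda,\rho)$ is then a \emph{real contact manifold}. The involution reverses the flow, and $\Fix(\rho)$ is a Legendrian link. A periodic orbit is \emph{symmetric} if its image is $\rho$-invariant or, equivalently, meets $\Fix(\rho)$. Periodic orbits are counted by their images.

\begin{example}
An irrational ellipsoid in $\C^2$ has exactly two periodic orbits. Both are symmetric with respect to complex conjugation.
\end{example}

Frauenfelder and Kang \cite{FK} constructed invariant disk-like global surfaces of section for dynamically convex flows on real three-spheres. By Kang's theorem on reversible maps \cite{Ka}, later refined in \cite{LWY}, such a flow has two or infinitely many symmetric periodic orbits. Kim \cite[Theorem 1.6]{Kim} extended this dichotomy to non-degenerate tight contact forms on $S^3$ under two assumptions. The involution is $(z_1,z_2)\mapsto(e^{i\theta_1}\bar z_1,e^{i\theta_2}\bar z_2)$, and there is no unknotted simple periodic orbit with self-linking number $-1$ and Conley--Zehnder index $2$. We remove all of these hypotheses.

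\begin{theorem}\label{thm:real}
Let $(M,\lambda,\rho)$ be a closed connected real contact three-manifold with $\Fix(\rho)\neq\emptyset$. Either there are infinitely many symmetric periodic orbits, or there are exactly two periodic orbits and both are symmetric.
\end{theorem}

By \cite{CGHHL1}, a Reeb flow with exactly two periodic orbits lives on $S^3$ or a lens space, is dynamically convex, and has irrationally elliptic orbits. On $S^3$ these orbits are unknotted with self-linking number $-1$. Together with Kim's criterion \cite[Theorem 1.2]{Kim}, this gives the following.

\begin{corollary}
In Theorem \ref{thm:real} there are infinitely many symmetric periodic orbits if some periodic orbit is non-symmetric, degenerate, or hyperbolic, or if $M$ is neither $S^3$ nor a lens space. If a real tight three-sphere with $\Fix(\rho)\ne\emptyset$ has finitely many symmetric periodic orbits, then each of them bounds an invariant disk-like global surface of section.
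\end{corollary}

A \emph{chord} of a subset of $M$ is an orbit segment of positive length with both endpoints in the subset. Chords are \emph{geometrically distinct} if their images differ. Every chord of $\Fix(\rho)$ lies on a symmetric periodic orbit. Theorem \ref{thm:real} therefore follows from the next statement, which involves no symmetry.

\begin{theorem}\label{thm:chords}
Let $L$ be a Legendrian knot in a closed connected contact three-manifold $(M,\lambda)$. If $L$ has only finitely many geometrically distinct chords, then there are exactly two periodic orbits, and $L$ meets both. In particular, every Legendrian knot has infinitely many chords.
\end{theorem}

The existence of one chord is a theorem of Hutchings and Taubes \cite{HT2}, which we use. The closest earlier result is due to Colin, Hryniewicz, and Rechtman \cite{CHR}. They proved the dichotomy for chords when the flow has a $\p$-strong Birkhoff section, and their theorem yields the dichotomy for symmetric orbits for such flows too. These include all strongly non-degenerate flows; see \cite{CM,CHR}. Theorem \ref{thm:chords} answers their question whether the Birkhoff section can be dispensed with.

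\begin{remark}
For periodic orbits that need not be symmetric, the ``two or infinity'' alternative goes back to \cite{HWZ}. It was proved for non-degenerate forms in \cite{CGHP,CDR} and for torsion $c_1(\xi)$ in \cite{CGHHL2}. Those theorems do not locate symmetric orbits, and Theorem \ref{thm:real} needs neither hypothesis. Theorem \ref{thm:real} also settles the three-dimensional case of the contact version of Seifert's conjecture discussed in \cite{KKK}.
\end{remark}

\noindent\textbf{Outline of the proof.}
If $L$ has few chords, it contains an arc whose interior has none. For each large $T$ we modify $\lambda$ so that this arc joins two invariant solid tori and flows out to an embedded box of length $2T$. Long flow boxes of this kind go back to Mohnke \cite{Mo}. Embedded contact homology supplies pseudoholomorphic curves whose action and topology are bounded independently of $T$ and of the almost complex structure. Similar uniform bounds are exploited in \cite{CGHHL2,CGP}.

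The new step is to adapt the almost complex structure to the box. A suitable curve must then cross the box at least $cT$ times, for some $c>0$, and the crossings cut it into rectangles of small area. These rectangles force both ends of the arc to lie on irrationally elliptic orbits. An index count modeled on \cite{HT1,CGHP} then produces a cylinder, and the rectangles prevent it from breaking. The Chern class is dealt with by Lutz twists away from the box.

\section{Applications}

Suppose that a Hamiltonian $H$ is invariant under an anti-symplectic involution $\rho$. If $\lambda$ is a primitive of the symplectic form on an energy level and $\lambda(X_H)>0$, then $\frac12(\lambda-\rho^*\lambda)$ has the same two properties. So every invariant energy hypersurface of contact type is a real contact manifold, and Theorem \ref{thm:real} applies.

\subsection{Brake orbits}
Let $H(q,p)$ be a Hamiltonian on $\R^4$ that is even in $p$. The periodic orbits meeting $\{p=0\}$ are called brake orbits.

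\begin{theorem}
A compact connected regular energy hypersurface of $H$ that is of contact type and meets $\{p=0\}$ carries two or infinitely many brake orbits.
\end{theorem}

This covers star-shaped levels and mechanical systems. For a mechanical system whose potential well is a disk, two brake orbits were found in \cite{GGP}.

\subsection{The restricted three-body problem}
Consider the Moser regularization of the planar circular restricted three-body problem. By \cite{AFKP}, its bounded energy components are of contact type below and slightly above the first critical value. They are diffeomorphic to $\R P^3$ and $\R P^3\#\R P^3$, respectively.

\begin{theorem}
For every mass ratio and every energy below the first critical value, each regularized bounded component carries two or infinitely many symmetric periodic orbits. Slightly above that value there are infinitely many.
\end{theorem}

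\section{Preliminaries}

\subsection{Curves from embedded contact homology}
We write $s$ for the first coordinate on $\R\times M$. Almost complex structures $J$ are $\R$-invariant, send $\p_s$ to $R$, and restrict to $d\lambda$-compatible structures on $\xi$. Functions, forms, and subsets of $M$ are pulled back to pseudoholomorphic curves without change of notation. An \emph{orbit set} is a finite set of simple periodic orbits with positive multiplicities. Its \emph{action} $\mathcal A$ is the total period.

Let $C$ be a connected curve that does not cover a trivial cylinder and whose positive ends have total action at most $A$. Then $ds\wedge\lambda\ge0$ on $C$, we have $d\lambda>0$ off a finite set, and
\begin{equation}\label{eq:action}
\area(C):=\int_Cd\lambda\le A,\qquad \int_{C\cap\{s=\mathrm{const}\}}\lambda\le A.
\end{equation}
If $c_1(\xi)$ is torsion, we fix a trivialization of a tensor power of $\xi$. It assigns to each periodic orbit $\gamma$ a rotation number $\rot(\gamma)\in\R$.

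\begin{proposition}\label{prop:ech}
Let $\lambda_*$ be a contact form on $M$ with torsion Chern class. There are numbers $A_k=O(\sqrt k)$ with the following property. Let $\lambda=f\lambda_*$ be non-degenerate, where $0<f\le1$. Let $x\in M$ lie on no periodic orbit, and let $J$ be generic.

For each $k$ there are orbit sets $\alpha_0,\dots,\alpha_k$ of action at most $A_k$, and $J$-holomorphic currents with positive ends $\alpha_j$ and negative ends $\alpha_{j-1}$, for $1\le j\le k$. The $j$th current is the disjoint union of covers of trivial cylinders and a connected embedded curve $C_j$ of index two through $(0,x)$. Moreover:
\begin{enumerate}
\item[(i)] Put
\[
J_0(j)=2\,\mathrm{genus}(C_j)-2+\sum(2n-\epsilon)\ \ge\ -\chi(C_j)\ \ge\ -1.
\]
The sum runs over the pairs of a simple orbit $\gamma$ and a sign such that $C_j$ has $n\ge1$ ends of that sign at covers of $\gamma$. Here $\epsilon=0$ if the current contains $\R\times\gamma$, and $\epsilon=1$ otherwise. If all periodic orbits of action at most $A_k$ satisfy
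\begin{equation}\label{eq:rot}
1+|\rot(\gamma)|\le\Lambda\,\mathcal A(\gamma),
\end{equation}
then $\sum_jJ_0(j)\le2k+4\Lambda A_k$.
\item[(ii)] Suppose that $C_j$ is a cylinder with a positive end at the $m$-fold cover of an elliptic orbit of rotation number $\theta\in\R/\Z$, and a negative end at a cover of another elliptic orbit. Then $\gcd(m,\lfloor m\theta\rfloor)=1$. If the component of $C_j$ in the moduli space is compact modulo translation, then $C_j$ projects to the interior of a Birkhoff section. That is, it projects to an embedded open annulus transverse to $R$, which all other orbits meet in forward and backward time.
\end{enumerate}
\end{proposition}

This collects results from \cite[Sections 2--4]{CGHP}. The currents are those counted by the $U$ map along a $U$-sequence. The number $A_k$ is the corresponding spectral invariant of $\lambda_*$, whose growth is given by \cite{CGHR}. For the bound in (i), recall that $J_0$ and the ECH index are additive. Their difference consists of twice a relative Chern number and one Conley--Zehnder index for each simple orbit in $\alpha_0$ or $\alpha_k$. An orbit $\gamma$ of multiplicity $m$ thus contributes at most $2m|\rot(\gamma)|+1$. The last assertion is \cite[Proposition 3.2]{CGHP}; see also \cite[Section 2]{CGHHL2}.

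\subsection{Tubes and flux}
Near a simple periodic orbit of period $\tau$ there are coordinates $(z,\zeta)\in\R/\Z\times\C$ in which
\begin{equation}\label{eq:normal}
\lambda=H\,dz+r\,d\varphi,\qquad r=\pi|\zeta|^2,\quad \varphi=\frac{\arg\zeta}{2\pi},\quad H=\tau+O(|\zeta|^2).
\end{equation}
To see this, start with a Martinet tube $f(dz+r\,d\varphi)$ and multiply $\zeta$ by $\sqrt f$. The orbit is \emph{irrationally elliptic} if its linearized return map is conjugate to an irrational rotation. In that case a $z$-dependent linear symplectic change of $\zeta$ gives $H=\tau-\theta r+O(|\zeta|^3)$ with $\theta$ irrational.

\begin{definition}
A \emph{tube} is a solid torus $N\subset M$ with a boundary collar $(\R/\Z)^2\times[r_*/2,r_*]$ in which the $\varphi$-circles are meridians and
\[
\lambda=\tau\,dz+r\nu,\qquad \nu=d\varphi-\theta\,dz.
\]
Here $(z,\varphi,r)$ are the coordinates, $\p N=\{r=r_*\}$, $\tau>0$, and $\theta$ is irrational. The tube is \emph{linear} if these extend to polar coordinates on $N$ as in \eqref{eq:normal}, with the same formula for $\lambda$. We denote by $y$ the affine function of $r$ that runs from $-3$ to $0$ across the collar.
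\end{definition}

Let $C$ be a curve as in \eqref{eq:action}. The collar contains no periodic orbit, so its intersection with $C$ is compact. Also $d\lambda=dr\wedge\nu$ there. Hence for all but finitely many values of $y$ the level set $\p_yC$ is a closed one-manifold. We orient it as the boundary of the part inside, so that $\nu>0$ on it. The \emph{flux}
\[
F=\int_{\p_yC}\nu=\frac13\int_{C\cap\,\mathrm{collar}}dy\wedge\nu
\]
does not depend on $y$. It is positive if $C$ meets the interior of the collar. Stokes' theorem on the two sides of $\p_yC$ gives
\begin{equation}\label{eq:slice}
\Big|\int_{\p_yC}\lambda\Big|\le A.
\end{equation}

Suppose that $N$ is linear, and let $m^\pm$ be the total multiplicities of the positive and negative ends of $C$ at the core. Then $\int_{\p_yC}dz=m^--m^+$, so
\begin{equation}\label{eq:flux}
F\equiv\theta(m^+-m^-)\pmod 1.
\end{equation}
The flux can now be computed on an arbitrarily thin torus around the core. An intersection of $C$ with the core contributes a positive integer to it. Thus \emph{$C$ misses the core if $F<1$.}

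\section{Bridges}

\begin{definition}
A \emph{bridge of length $T$} consists of tubes $N_0,N_1$, equal or disjoint, and an embedded box
\[
B=[-3,4]\times[0,\omega]\times[-T,T]\ni(x,b,t),\qquad R=\p_t,\quad\lambda(\p_x)=0.
\]
The part $\{x\le0\}$ lies in the collar of $N_0$, where $x=y$ and $db=\nu$. The part $\{x\ge1\}$ lies in the collar of $N_1$, where $x=1-y$ and $db=-\nu$. The rest of $B$ is disjoint from the tubes.
\end{definition}

Note that $\lambda=dt$ on each slice $\{b=\mathrm{const}\}$, and that $B$ meets no periodic orbit of period at most $2T$. We write $\tau_i,\theta_i$ for the parameters of $N_i$.

\begin{proposition}\label{prop:bridge}
Suppose that $L$ has finitely many geometrically distinct chords. Then one can label each end $i\in\{0,1\}$ as \emph{elliptic} or \emph{slow}, and find numbers $\bar\tau_i>0$ and, for each elliptic end, an irrationally elliptic simple orbit $\gamma_i$ of period $\bar\tau_i$ meeting $L$, so that the following holds.

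Let $\mathcal Q$ be a finite set of simple periodic orbits such that $c_1(\xi)+2\sum_{Q\in\mathcal Q}n_Q\mathrm{PD}[Q]$ is torsion for some integers $n_Q$. Then there are constants $c,\Lambda>0$, a contact form $\lambda_*$ with torsion Chern class, and for each large $T$ a non-degenerate contact form $\lambda_T$ on $M$ with a bridge of length $T$, such that:
\begin{enumerate}
\item[(B1)] The product $\omega T$ is constant. As $T\to\infty$, we have $r_*\to0$ and $\tau_i\to\bar\tau_i$.
\item[(B2)] At an elliptic end, $\tau_i=\bar\tau_i$ and $\theta_i$ converges to an irrational number. The core of $N_i$ is isotopic to $\gamma_i$, and if $\gamma_i\notin\mathcal Q$, then $N_i$ is linear with core $\gamma_i$. At a slow end, $N_i$ is linear and
\[
\frac cT\le|\theta_i|\le\frac{\tau_i}{10T},\qquad\theta_i(\bar\tau_i-\tau_i)\ge0.
\]
\item[(B3)] If $N_0=N_1$, then no path $\sigma$ in $\p N_0$ joining $(0,b,0)$ and $(1,b,0)$, in either direction, has both $0<\int_\sigma\nu<\frac14$ and $-c<\int_\sigma dz<0$.
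\item[(B4)] Up to a diffeomorphism, $\lambda_T=f_T\lambda_*$ with $0<f_T\le1$. For each $A$ and all sufficiently large $T$, the periodic orbits of $\lambda_T$ of action at most $A$ satisfy \eqref{eq:rot}.
\item[(B5)] Suppose that both ends are elliptic, and that $\gamma_0\ne\gamma_1$ are torsion in $H_1(M)$ and not in $\mathcal Q$. Then there are closed one-forms $\vartheta_i$ on $M\setminus\gamma_i$, equal to $d\varphi-\kappa_i\,dz$ near $\gamma_i$ for constants $\kappa_i$, with $|\vartheta_i(R_{\lambda_T})|\le\Lambda$. If $\lambda$ has a third periodic orbit, then $\lambda_T$ has one whose period is bounded and whose class in $H_1(M\setminus(\gamma_0\cup\gamma_1))$ is independent of $T$.
\end{enumerate}
\end{proposition}

\begin{proof}
``Bounded'' means bounded independently of $T$. Let $S$ be a large multiple of $T$, and call a compact set \emph{free} if it has no chord of length at most $S$. We shall divide $S$ by a fixed constant a few times without renaming it. To \emph{slide} a curve or surface is to move its points along the flow by a bounded smooth function. A free curve nowhere tangent to $R$ stays free when it is slid, or thickened slightly in a surface transverse to $R$. All small parameters are chosen after $T$ and $S$.

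\smallskip\noindent
\emph{Step 1: an arc.}
Only finitely many points of $L$ are endpoints of chords, and $L$ has a chord by \cite{HT2}. A \emph{loop} is a subarc of $L$ whose endpoints are distinct points of one non-periodic orbit and which has no other chord. Sliding closes a loop up to an embedded circle with one corner. The integral of $\lambda$ over this circle is, up to sign, the length of the chord, so it is non-zero.

If $L$ meets a periodic orbit, start at such a point and follow $L$. Stop on first reaching either a point of a periodic orbit, possibly the starting point, or a point $q$ on the orbit of an earlier point $p$. In the first case let $a$ be the arc traversed. In the second case $[p,q]$ is a loop, and we let $a$ end at $p$.

If $L$ meets no periodic orbit, a minimal subarc $[p,q]$ with a chord is a loop. Follow $L$ beyond $q$ to the first point $q'$ that lies on the orbit of an earlier point $p'$. This happens at the latest on returning to $p$. If $p'$ comes after $q$, then $[p',q']$ is a second loop and we put $a=[q,p']$. Otherwise put $a=[q,q']$.

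After sliding, each end of $a$ lies on a periodic orbit or on a closed-up loop. The graph formed by $a$ and these loops has no chords except segments of those periodic orbits. Call an end \emph{elliptic} if it lies on an irrationally elliptic orbit $\gamma_i$, and \emph{slow} otherwise.

\smallskip\noindent
\emph{Step 2: circles at the slow ends.}
At each slow end we shorten $a$ and attach a smooth circle $K$, nowhere tangent to $R$, with the following properties.
\begin{enumerate}
\item[(a)] The union of $a$ and the circles is free, apart from segments of the $\gamma_i$. The end of $a$ meets $K$ transversally inside an annulus transverse to $R$. If there are two slow ends, their circles are disjoint or equal. If they are equal, both ends arrive from the same side.
\item[(b)] Orient $K$ so that $\tau=\int_K\lambda>0$. Put $\varsigma=1$ if parallel circles on the side of $a$ have larger action, and $\varsigma=-1$ otherwise. Then $\varsigma(\tau-\bar\tau)$ is positive and as small as we wish, where $\bar\tau>0$ is independent of $T$.
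\item[(c)] The integrals of $\lambda$ over subarcs of $K$ are bounded. So is the winding of the tangent of $K$, projected to $\xi$, in a fixed frame near the loop or the periodic orbit.
\end{enumerate}

If the end lies on a loop, let $K$ be a close smooth push-off of the loop toward the side from which $a$ arrives. Use two push-offs if the two ends arrive at one loop from opposite sides. Then (a)--(c) hold, with $\bar\tau$ the length of the chord.

Suppose that the end lies on a periodic orbit $\gamma$, with local return map $\psi$. It projects to a germ $\ell$ of a half-arc at the origin of the transverse disk. If the other end lies on $\gamma$ too, it gives a second germ $\ell'$. All iterates of these germs are pairwise disjoint off the origin. Their lifts to the universal cover of the punctured disk are therefore totally ordered, and we keep the names $\ell,\ell'$ for chosen lifts.

The lifts of the iterates of $\psi$ form a group $\Z^2$ that preserves the order. The translation number of the derivative, acting on rays, is a homomorphism $\Z^2\to\R$. Its values are rational, because $\gamma$ is not irrationally elliptic. Let $G$ be the generator of its kernel with $\ell<G\ell$. It is a lift of $\psi^{\pm d}$ for some $d\ge1$.

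No $G'\in\Z^2$ satisfies $\ell<G'\ell<G\ell$. Indeed, this would give $\ell<G'^j\ell<G^j\ell$ for all $j>0$. Then $G'$ would lie in the kernel and be a power of $G$, which is absurd. So the translates of the open wedge $W$ between $\ell$ and $G\ell$ are pairwise disjoint. The same holds for the wedge between $\ell'$ and $G\ell'$. It follows that $W$ contains at most one translate of $\ell'$, and that if it contains none, then the two families of wedges are disjoint.

Cut a small triangle $\Delta$ off $W$ by a short arc from a point $p\in\ell$ to $Gp$. If $W$ contains a translate of $\ell'$, let the arc cross it once. Choose the arc so that sliding closes it up smoothly, and call the resulting circle $K$. Delete the parts of $a$ that correspond to $\Delta$. This gives (a). Stokes' theorem gives $\tau=d\,\mathcal A(\gamma)+\varsigma\,\area(\Delta)$, which is (b) with $\bar\tau=d\,\mathcal A(\gamma)$. The theorem of turning tangents for $\Delta$ gives the winding bound in (c). Note also that $K$ winds a bounded number of times around $\gamma$.

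\smallskip\noindent
\emph{Step 3: linear tubes.}
At an elliptic end use \eqref{eq:normal}. Project the end, or both ends if $\gamma_0=\gamma_1$, to the disk $\{z=0\}$. If an iterate of one end is tangent to the other at the origin, turn the latter slightly away from that iterate near the origin. Close to the origin the ends then lie in thin sectors, whose first $2S/\tau$ iterates under the rotation by $\theta$ are pairwise disjoint.

Now cut off the cubic term of $H$ in a much smaller neighborhood. This change is $C^2$-small, so the return map stays $C^1$-close to the rotation near the origin. Hence no chord of length at most $S$ is created. We obtain a linear tube around $\gamma_i$, and we cut $a$ at its boundary.

At a slow end, take a thin transverse annulus around $K$. By (c) it can be slid so that its flow-out for $|t|\le S/2$ has coordinates with
\[
\lambda=dt+(\tau+w)\,dz',\qquad z'\in\R/\Z.
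\]
We may assume that $a$ meets this region only in $\{t=0,\ \varsigma w\ge0\}$. Put $\mu=S/(8\tau)$, $z=z'+t/\tau$, $t=\tau\mu u$, and $w=\varsigma\varepsilon v$, with $\varepsilon$ small. Then $\lambda=\tau\,dz+\varsigma\varepsilon(v\,dz-\mu v\,du)$. Replace this form by
\begin{equation}\label{eq:island}
\tau\,dz+\varsigma\varepsilon\big(h\,dz-\mu(v\,du-dg)\big).
\end{equation}
Here $h$ and $g$ are fixed functions of $(u,v)$. Outside the disk of radius $3$ we take $h=v$ and $g=0$. On the unit disk we take $h=(u^2+v^2)/2$ and $g=uv/2$. We also require $h_v>0$ on $\{u=0,\ v>0\}$.

For small $\varepsilon$ the form \eqref{eq:island} is contact, with Reeb field
\begin{equation}\label{eq:drift}
(\tau+O(\varepsilon))^{-1}\big(\p_z+\mu^{-1}(h_v\p_u-h_u\p_v)\big).
\end{equation}
Over the unit disk it defines a linear tube with $r=\pi\varepsilon\mu(u^2+v^2)$ and $\theta=-\varsigma/(2\pi\mu)$. We choose $S$ so that $\theta$ is irrational. By (b), $\theta(\bar\tau-\tau)>0$. Cut $a$ at $v=1$. By \eqref{eq:drift}, an orbit leaving $\{u=0,\ v\ge1\}$ needs a fixed fraction of $S$ to return to this set or to leave the region. So $a$ is still free.

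\smallskip\noindent
\emph{Step 4: the box.}
We first make room at the endpoints of $a$. Consider one tube, and slide the endpoints on it to $\{z=0\}$. If there are two, let $\delta$ be their angular difference; otherwise ignore $\delta$ below. Put $n=\lceil10T/\tau\rceil$. Freeness gives
\begin{equation}\label{eq:cell}
j\theta\notin\Z\quad(0<j\le2n),\qquad\delta+j\theta\notin\Z\quad(|j|\le n).
\end{equation}

Let $I$ be the open interval between consecutive Farey fractions of order $2n$ that contains $\theta$. Over $I$ the lines excluded by the second condition do not cross. So the component $\Omega$ of the set \eqref{eq:cell} containing $(\theta,\delta)$ is a strip over all of $I$. The mediant of the endpoints of $I$ has denominator in $(2n,4n]$. Choose an irrational $\theta'$ very close to it, and $\delta'$ in the middle of the fiber of $\Omega$. At $(\theta',\delta')$, all the numbers in \eqref{eq:cell} have distance at least $1/(10n)$ from $\Z$.

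Replace the form in the tube by $H(r)\,dz+r\,d\varphi$, where $H=\tau-\theta r$ near the boundary, $H=\tau-\theta'r$ near the core, and $-H'\in I$. This is possible since $\theta$ is interior to $I$. Let $N_i$ be a small linear tube around the core. Prolong the ends of $a$ to $\p N_i$ inside $\{z=0\}$, as graphs over $r$ whose angular difference satisfies $(-H'(r),\delta(r))\in\Omega$.

At an elliptic end, $I$ shrinks to $\theta$ as $T\to\infty$. At a slow end, $0\in\p I$ because $S\gg T$. So $\theta'$ has the sign of $\theta$, and $|\theta'|$ is close to $1/(2n+1)$. This gives (B2).

Put $\omega=\min(\bar\tau_0,\bar\tau_1)/(200T)$. The prolonged arc, together with meridional intervals of length $\omega$ centered at its endpoints, has no chord of length at most $5T$. Thicken it to a transverse band that is very thin except near the endpoints, where it widens to these intervals. Continue the band radially through the collars. Choose coordinates $(x,b)$ on it as in the definition of a bridge, and slide it so that the lines $b=\mathrm{const}$ become Legendrian. Its flow-out for $|t|\le T$ is the box, and (B1) holds.

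\smallskip\noindent
\emph{Step 5: property \textup{(B3)}.}
Let $N_0=N_1$, and let $D_b\in\R/\Z$ be the difference of the $z$-coordinates of $(1,b,0)$ and $(0,b,0)$. Fix $T$ and let the small parameters of Steps 2--4 tend to zero. Then $D_b$ converges uniformly to a number $D$ independent of $T$. Indeed, up to sign, $\bar\tau D$ is the action of a fixed closed curve, formed by the arc of Step 1 and a path along the loop or the periodic orbit. If $D\ne0$, then (B3) follows.

If $D=0$, first bend $a$ slightly near an interior point, changing $\int_a\lambda$ by $\pm\varepsilon'$. Then take all other parameters much smaller than $\varepsilon'$. Now $D_b$ is close to $0$, non-zero, and has whichever sign we prefer.

The paths from $(0,b,0)$ to $(1,b,0)$ with $|\int dz|<\frac12$ have $\int\nu\in f_b+\Z$ for some $f_b$. Since $\nu(R)=0$, the bending does not affect $f_b$. Moreover, $f_b$ varies continuously by at most $2\omega$, and it is never an integer because the box is embedded. Hence at most one of the two directions admits such a path with $0<\int\nu<\frac14$, and this direction does not depend on $b$. Choose the bending so that $\int dz>0$ in that direction.

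\smallskip\noindent
\emph{Step 6: the Chern class.}
For large $T$, each $Q\in\mathcal Q$ misses the box, the collars, and the regions \eqref{eq:island}. In a neighborhood of $Q$ disjoint from them, cut off $H-\mathcal A(Q)$ in \eqref{eq:normal}, so that $H$ is constant near $Q$. The cut-off functions are $C^2$-bounded, however thin the neighborhood is. Replace $Q$ by the torus $\{r=0\}$.

Along this torus glue in a solid torus $V_Q$ with the same meridian. It carries a fixed contact form, equal to $\mathcal A(Q)\,dz+r\,d\varphi$ with $r\le0$ near its boundary. To construct $V_Q$, take the solid torus inserted by a full Lutz twist, and perform a simple Lutz twist along a transverse knot homologous to $-n_Q$ times its core. The manifold is again $M$, and $c_1$ changes by $2n_Q\mathrm{PD}[Q]$; see \cite[Section 4.3]{Ge}. So $c_1$ is now torsion.

Let $\lambda_*$ be the result of applying this step alone to $\lambda$, with fixed small neighborhoods. Our form is joined to $\lambda_*$ by a bounded number of linear paths $\lambda_\sigma$ of contact forms. These undo Steps 4 and 3 and change the cut-offs. By \eqref{eq:normal} and \eqref{eq:island}, the functions $\dot\lambda_\sigma(R_{\lambda_\sigma})$ are bounded. They control the logarithm of the conformal factor in Gray's theorem. After rescaling $\lambda_*$ we get the first part of (B4).

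Now fix $A$ and let $T$ be large. The shells inserted in Step 4 are invariant, and contain no periodic orbit with at most $2n$ turns. Consider an orbit of action at most $A$ that meets a region \eqref{eq:island}. It projects to a closed orbit of $h_v\p_u-h_u\p_v$ of period $O(A/\mu)$, which must be constant. By \eqref{eq:drift} and (c), such an orbit satisfies \eqref{eq:rot}.

Elsewhere the forms are fixed on the $V_Q$ and $C^2$-bounded in the original coordinates of $M$. Near $Q$ we may assume that the chosen trivialization differs from the Cartesian one by $e^{2\pi i(j\varphi+lz)}$, with $j,l$ fixed. The function $d\varphi(R)$ is bounded there, since $dH=O(|\zeta|)$. So periods are bounded below and the linearized flow rotates at bounded speed. This proves \eqref{eq:rot}.

In (B5), the form $\vartheta_i$ exists because $\gamma_i$ is torsion. Take it to be a constant multiple of $dz$ near each $Q$, and extend it over $V_Q$. Then $\vartheta_i(R)$ is bounded. A third orbit of $\lambda$ survives our modifications unless it is some $Q\in\mathcal Q$. In that case use a periodic orbit in $V_Q$ near $\p V_Q$.

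Finally, make the form non-degenerate by a $C^\infty$-small perturbation that keeps this third orbit, as in \cite[Section 6]{HWZ}. The perturbation can be supported outside the box, the collars, and the linear tubes, because the only periodic orbits contained in their union are the irrationally elliptic cores. If it is small enough, all bounds persist with slightly larger constants.
\end{proof}

\section{Pseudoholomorphic curves crossing a bridge}\label{sec:curves}

Fix $k$, put $A=A_k$, and let $T$ be large. Give the contact structure of $\lambda_T$ the metric $dy^2+\nu^2$ over the collars and $dx^2+db^2$ over the box. The two agree on the overlap. Choose a generic $J$ that is within $T^{-2}$ of the rotation by a right angle over these sets. Apply Proposition \ref{prop:ech} to $\lambda_T$, to $J$, and to a point in the interior of the collar of $N_0$. By (B4),
\[
-\chi(C_j)\le3k+4\Lambda A\qquad\text{for all }j.
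\]

In this section we write $\lambda$ for $\lambda_T$. We let $C$ be one of these curves, and $F_i$ its flux at $N_i$. We assume that
\begin{equation}\label{eq:eta}
F:=\max(F_0,F_1)\ge\eta
\end{equation}
for some $\eta>0$ independent of $T$. No upper bound on $F$ is assumed. The constants implicit in $\lesssim$ may depend on $k$ and $\eta$, but not on $T$ or $C$.

With respect to any conformal metric on $C$, the density of $ds\wedge\lambda$ is $|ds|^2=|\lambda|^2$. The density of $dy\wedge\nu$ is comparable to $|dy|^2$ and to $|\nu|^2$. The same holds for $dx$ and $db$.

\begin{lemma}\label{lem:var}
In each collar there is a regular level $y_i\in[-2,-1]$ with
\[
\int_{\p_{y_i}C}|ds|+|dz|\lesssim F\sqrt T.
\]
\end{lemma}

\begin{proof}
Let $\beta(y)\in[0,1]$ be a fixed function supported in $(-\frac52,-\frac12)$ and equal to $1$ on $[-2,-1]$. Put $E=\int_C\beta^2ds\wedge\lambda<\infty$. By the coarea formula and Cauchy--Schwarz,
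\[
\int_{-2}^{-1}\Big(\int_{\p_yC}|ds|+|\lambda|\Big)dy\lesssim\sqrt{EF}.
\]
Since $\tau\,dz=\lambda-r\nu$, it suffices to prove $E\lesssim FT$.

Let $l(s)$ be the integral of $|dy|+|\nu|$ over the part of a level set of $s$ that lies in the collar. Parametrize the level curves by $\lambda$. Their total length is at most $A$, so Cauchy--Schwarz gives
\begin{equation}\label{eq:l}
\int_\R l(s)^2ds\lesssim\int_{C\cap\,\mathrm{collar}}dy\wedge\nu\lesssim F.
\end{equation}

\emph{Elliptic end.} Let $\Gamma$ be a component of a regular level of $s$ that meets the support of $\beta$, and let $l_\Gamma$ be its contribution to $l(s)$. If $l_\Gamma$ is below a small constant, then $\Gamma$ stays in the collar. It is then null-homologous there, because $|\int_\Gamma dz|\lesssim1$, $|\int_\Gamma\nu|\le l_\Gamma$, and $\theta$ is close to a fixed irrational number. So for $p\in\Gamma$,
\[
\int_\Gamma\lambda=\int_\Gamma(r-r(p))\,\nu\lesssim l_\Gamma^2.
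\]
If $l_\Gamma$ exceeds that constant, then $\int_\Gamma\lambda\le A\lesssim l_\Gamma^2$ as well. Thus $E\lesssim F$ by \eqref{eq:l}.

\emph{Slow end.} From $\theta\lambda=\tau\,d\varphi-(\tau-\theta r)\nu$ we get
\begin{equation}\label{eq:E}
\theta E=\tau\int_C\beta^2ds\wedge d\varphi-\int_C\beta^2(\tau-\theta r)\,ds\wedge\nu.
\end{equation}
The function $\beta e^{2\pi i\varphi}$, extended by zero, maps a regular level of $s$ to a union of closed plane curves. The isoperimetric inequality, together with $d\varphi=\nu+\theta\,dz$ and \eqref{eq:action}, gives on that level
\[
\Big|\int\beta^2d\varphi\Big|\lesssim\Big(l(s)+|\theta|\int\beta\lambda\Big)^2\lesssim l(s)^2+\theta^2\int\beta^2\lambda.
\]
So the first term on the right of \eqref{eq:E} has absolute value $\lesssim F+\theta^2E$. For the second, the Cauchy--Riemann equation gives
\[
ds\wedge\nu=dy\wedge\lambda+O(T^{-2})(ds\wedge\lambda+dy\wedge\nu)\quad\text{on }C,
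\]
and $\int_C\beta^2(\tau-\theta r)\,dy\wedge\lambda$ is bounded by \eqref{eq:slice}. Using (B2) we obtain $E/T\lesssim F+E/T^2$. Hence $E\lesssim FT$.
\end{proof}

If $N_0=N_1$, take $y_0=y_1$. Let $N_i'\subset N_i$ be the solid torus bounded by $\{y=y_i\}$, and let $\Sigma$ be the part of $C$ outside the interiors of $N_0'$ and $N_1'$. A \emph{rung} is an arc of $C$ in a slice $\{b=\mathrm{const}\}$ of the box along which $x$ increases from $y_0$ to $1-y_1$. Rungs are properly embedded in $\Sigma$.

\begin{lemma}\label{lem:rungs}
Some slice contains $n\gtrsim FT$ disjoint rungs.
\end{lemma}

\begin{proof}
By symmetry assume $F=F_0$. Put $\Gamma=\p_{y_0}C$.

We first count starting points. Let $\Psi\colon\p N_0'\to[0,1]$ be a product of bump functions of $b$ and $t$. We take it supported in $\{x=y_0,\ |t|\le T/2\}$ and equal to $1$ where $\omega/4\le b\le3\omega/4$ and $|t|\le T/4$, with $|R\Psi|\lesssim1/T$. Its mean $\bar\Psi(z)$ over a meridian satisfies $\bar\Psi\gtrsim\omega T\gtrsim1$.

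Write $\Psi-\bar\Psi=\p_\varphi f$, where $f$ has mean zero on each meridian. Since $R$ has constant coefficients, $|Rf|\lesssim1/T$. Now $df=(\p_\varphi f)\nu+\tau_0(Rf)\,dz$ has integral zero over $\Gamma$. By Lemma \ref{lem:var},
\[
\int_\Gamma\Psi\nu=\int_\Gamma\bar\Psi\nu-\tau_0\int_\Gamma(Rf)\,dz\gtrsim F.
\]
Let $n_0(b)$ be the number of points of $\Gamma$ in $\{x=y_0,\ |t|\le T/2\}$ with the given $b$. We conclude that $\int_0^\omega n_0(b)\,db\gtrsim F$.

For all but finitely many $b$, the functions $(x,b)$ are local coordinates on $C$ along the slice. From each starting point follow the slice in the direction of increasing $x$. Call the point \emph{bad} if $\int|ds|+|dt|$ reaches $T/2$ before $x$ reaches $1-y_1$. Since $C$ is proper, every other starting point gives a rung, and these rungs are disjoint.

Each component of $\Gamma$ has positive flux, so it satisfies $\int|dz|+\nu\ge1$. By Lemma \ref{lem:var} there are $\lesssim F\sqrt T$ components, and the $T/2$-neighborhood $\mathcal W\subset\R$ of $s(\Gamma)$ has measure $\lesssim FT^{3/2}$. A bad point gives an arc in $\{s\in\mathcal W\}$ with $\int(\p_xs)^2+(\p_xt)^2\,dx\gtrsim T^2$. Since $dt=\lambda$ on slices,
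\[
T^2\int_0^\omega n_{\mathrm{bad}}(b)\,db\lesssim\int_{C\cap\{s\in\mathcal W\}}ds\wedge\lambda\lesssim FT^{3/2}.
\]
Thus $\int_0^\omega(n_0-n_{\mathrm{bad}})\,db\gtrsim F$. The lemma follows since $\omega\lesssim1/T$.
\end{proof}

Fix such a slice. A \emph{rectangle} is a disk cut out of $\Sigma$ by two of its rungs and two arcs $\sigma_0,\sigma_1\subset\p\Sigma$, where $\sigma_0$ joins the initial points and $\sigma_1$ joins the terminal points. The two sides may come from the same rung. Orient $\sigma_i$ so that $f_i:=\int_{\sigma_i}\nu>0$, and close it up by an orbit segment in the box. This gives a class $c_i\in H_1(\p N_i')$. Put $m_i=\int_{c_i}dz\in\Z$, so that
\begin{equation}\label{eq:f}
f_i=\int_{c_i}\nu\equiv-m_i\theta_i\pmod1.
\end{equation}
The projection of the rectangle to $M$, together with a two-chain in the slice, forms a chain $Y$ with $\p Y=-c_0-c_1$. Since $d\lambda$ vanishes on the slice, Stokes' theorem gives
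\begin{equation}\label{eq:stokes}
-m_0\tau_0-m_1\tau_1=\area+r_0f_0+r_1f_1>0,
\end{equation}
where $r_i$ is the value of $r$ on $\p N_i'$.

\begin{lemma}\label{lem:rect}
There is a rectangle with $\area+f_0+f_1\lesssim1/T$ and $|m_i|\le2T/\tau_i+1$.
\end{lemma}

\begin{proof}
A disk component of $C\cap N_i'$ has positive integer flux. Hence $\chi(\Sigma)\ge\chi(C)-2F$. Cut $\Sigma$ along the $n$ rungs. For each piece $P$, let $e(P)$ be the number of its sides that come from rungs. Then
\[
\sum_Pe(P)=2n,\qquad\sum_P\Big(\chi(P)-\frac{e(P)}2\Big)=\chi(\Sigma).
\]

Positive terms in the second sum come only from disks with $e\le1$. We claim that there are $\lesssim F$ of these. At most $8F$ of them have flux $f\ge\frac14$ along $\p\Sigma$. For any other, Stokes' theorem gives
\[
\area(P)+r_if=-\tau_i\int_\sigma dz.
\]
If $e=0$, then $\sigma$ is the boundary circle, and $\int_\sigma dz$ is a negative integer. If $e=1$, then $N_0=N_1$, and $\sigma$ is the boundary arc prolonged by orbit segments to $t=0$. Its radial projection to $\p N_0$ is a path as in (B3), so $\int_\sigma dz\le-c$. Since $r_i\to0$, in both cases $\area(P)\gtrsim1$. The claim now follows from \eqref{eq:action}.

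Disks with $e=2$ contribute zero, and every remaining piece contributes at most $-e(P)/6$. So all but $\lesssim F$ of the rungs have a disk with $e=2$ on both sides. For such a rung, either one of the two disks is a rectangle, or both have oppositely directed rungs and their union is a rectangle.

We obtain $\gtrsim FT$ rectangles, in which no piece is used more than twice. Their total area is $\lesssim1$ and their total flux is $\lesssim F$. The total integral of $|dz|$ over their arcs $\sigma_i$ is $\lesssim F\sqrt T$. So one of them has $\area+f_0+f_1\lesssim1/T$ and $\int_{\sigma_i}|dz|\le1$. The closing orbit segments have length at most $2T$, which gives the bound on $m_i$.
\end{proof}

\section{Proof of Theorems \ref{thm:real} and \ref{thm:chords}}

Assume that $L$ has finitely many geometrically distinct chords. A theorem of Taubes \cite{Ta}, valid for every contact form, provides an orbit set $\alpha$ such that $c_1(\xi)+2\mathrm{PD}[\alpha]$ is torsion. Let $\mathcal Q$ consist of its simple orbits, and apply Proposition \ref{prop:bridge}.

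\subsection{The two ends}

\begin{lemma}\label{lem:ends}
Both ends are elliptic, $\gamma_0\ne\gamma_1$, and both orbits are torsion in $H_1(M)$.
\end{lemma}

\begin{proof}
If there is a slow end, number it $0$. Choose $k>2A_k/\bar\tau_0$, and take the curves of Section \ref{sec:curves}. They pass through the collar of $N_0$, so $F_0(C_j)>0$ for all $j$. We first check that one of them satisfies \eqref{eq:eta}.

Suppose that end $0$ is elliptic. If $F_0\le1$, then $\int_{\p_yC_j}dz$ is bounded by \eqref{eq:slice}. Since $\theta_0$ converges to an irrational number, $F_0$ is bounded away from zero. So every $C_j$ satisfies \eqref{eq:eta}.

Suppose that end $0$ is slow. Let $\mu_j\le A/\tau_0$ be the multiplicity of the core of $N_0$ in $\alpha_j$. Assume that $F_0(C_j)<\frac12$ for all $j$. Since $\theta_0\to0$, \eqref{eq:flux} gives $F_0(C_j)=\theta_0(\mu_j-\mu_{j-1})$. Then $\mu_j$ is strictly monotone, contrary to the choice of $k$. So some $C_j$ has $F_0\ge\frac12$.

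Lemma \ref{lem:rect} and \eqref{eq:stokes} now give, for each large $T$, a rectangle with
\begin{equation}\label{eq:small}
0<-m_0\tau_0-m_1\tau_1\lesssim1/T.
\end{equation}
If end $i$ is slow, then $|m_i\theta_i|<\frac12$ by (B2), and \eqref{eq:f} gives $f_i=-m_i\theta_i$. It follows that $|m_i|\lesssim1$ and $-m_i(\bar\tau_i-\tau_i)\ge0$. If end $i$ is elliptic, then $\bar\tau_i=\tau_i$. So if end $0$ were slow, \eqref{eq:small} would show that both $m_0$ and $m_1$ are bounded, and that $-m_0\bar\tau_0-m_1\bar\tau_1$ is positive and tends to zero. This is impossible for bounded integers.

Thus both ends are elliptic. The chain $Y$ shows that $(m_0,m_1)$ lies in the subgroup of $\Z^2$ defined by $m_0[\gamma_0]+m_1[\gamma_1]=0$ in $H_1(M)$. By \eqref{eq:small}, the function $m_0\bar\tau_0+m_1\bar\tau_1$ takes arbitrarily small non-zero values on this subgroup. So $\bar\tau_0/\bar\tau_1$ is irrational and the subgroup has rank two.
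\end{proof}

We may therefore delete $\gamma_0$ and $\gamma_1$ from $\mathcal Q$ and apply Proposition \ref{prop:bridge} again. From now on $N_0$ and $N_1$ are disjoint linear tubes with cores $\gamma_0$ and $\gamma_1$, and (B5) holds. As above, every $C_j$ satisfies \eqref{eq:eta}. It therefore has rungs, so $F_1(C_j)>0$ as well.

\subsection{A cylinder}

\begin{lemma}\label{lem:cyl}
For a suitable $k$ and all large $T$, one of the $C_j$ is a cylinder with a positive end at a cover of one $\gamma_i$ and a negative end at a cover of the other. Its fluxes lie in $(0,1)$, and its area is less than $1/(2\Lambda)$.
\end{lemma}

\begin{proof}
In this proof the constants in $O(\cdot)$ are independent of both $k$ and $T$. Fix $i$, and let $\mu_j$ be the multiplicity of $\gamma_i$ in $\alpha_j$. Stokes' theorem for $\vartheta_i$ on the part of $C_j$ outside $N_i$ gives
\[
F_i(C_j)=\Theta_j-\Theta_{j-1},\qquad\Theta_j=(\theta_i-\kappa_i)\mu_j+\int_{\alpha_j\setminus\gamma_i}\vartheta_i.
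\]
By (B5), $\sum_jF_i(C_j)=O(A_k)=O(\sqrt k)$. Put
\[
\Phi_j=\theta_i\mu_0+\sum_{l\le j}F_i(C_l).
\]
This sequence is strictly increasing, and $\Phi_j\equiv\theta_i\mu_j$ modulo $1$ by \eqref{eq:flux}. Call $j$ \emph{good} if $\area(C_j)<1/(2\Lambda)$ and, for both values of $i$, the interval $[\Phi_{j-1},\Phi_j]$ contains no integer. The areas add up to at most $A_k$, so all but $O(\sqrt k)$ indices are good.

Let $j$ be good. Then $0<F_i(C_j)<1$. So $C_j$ misses $\gamma_i$, and by \eqref{eq:flux} it has an end at $\gamma_i$. We claim that the $j$th current contains $\R\times\gamma_i$. If not, the positive ends of $C_j$ at $\gamma_i$ have total multiplicity $\mu_j$. The part of $C_j$ in a very thin tube around $\gamma_i$ misses $\{s=0\}$. Its portion in $\{s>0\}$ has flux $F^+\equiv\theta_i\mu_j$, with $0\le F^+\le F_i(C_j)$. Then $\Phi_j-F^+$ is an integer in $[\Phi_{j-1},\Phi_j]$, a contradiction.

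Thus each $\gamma_i$ contributes at least $2$ to the sum defining $J_0(j)$. Hence $J_0(j)\ge2$, with equality only if $C_j$ is a cylinder with one end at each $\gamma_i$. If equality held for no good $j$, then $\sum_jJ_0(j)\ge3k-O(\sqrt k)$. For large $k$ this contradicts Proposition \ref{prop:ech}(i). Finally, the two ends have opposite signs, since periods are at least $1/\Lambda$ by \eqref{eq:rot}.
\end{proof}

Fix this $k$, and let $C$ be the cylinder. We pass to a sequence $T\to\infty$ and renumber so that the positive end is at $\gamma_0^m$. Let $c_C\in H_1(\p N_0')\cong\Z^2$ be the class of $\p_{y_0}C$. Since $0<F_0<1$, its $(z,\varphi)$-components are $-(m,\lfloor m\theta_0\rfloor)$. So $c_C$ lies in a finite set independent of $T$. It is primitive by Proposition \ref{prop:ech}(ii).

\begin{lemma}\label{lem:noorbit}
Fix a non-zero class $c'\in H_1(\p N_0')$. For large $T$, no periodic orbit of $\lambda_T$ in $M\setminus(\gamma_0\cup\gamma_1)$ of period at most $T$ is homologous to $c'$ in that complement.
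\end{lemma}

\begin{proof}
We first show that $\Sigma$ is a compact annulus. Each circle of $\p\Sigma$ has flux in $(0,1)$. Hence $\int dz\ne0$ on it, and $|\int\lambda_T|\ge\tau_i-r_*>\area(C)$. So no such circle bounds a disk in $C$. A compact component of $C\cap N_i'$ would have zero flux, because $C$ misses $\gamma_i$ and $\nu$ is closed. So there is no such component, and $C\setminus\Sigma$ consists of the two ends.

By Lemma \ref{lem:rungs}, the rungs cut $\Sigma$ into $n\gtrsim T$ rectangles. Their classes $c_0$ add up to $c_C$.

Suppose that $P$ is an orbit as in the statement. It misses the tubes and the box. For each rectangle, $P$ therefore meets the chain $Y$ only in the rectangle itself, and $Y\cdot P\ge0$ by positivity of intersections. On the other hand, $Y$ is a relative cycle in the complement of $N_0'\cup N_1'$. Thus $Y\cdot P=\pm c_0\cdot c'$, where the product is the intersection form of the torus and the sign is the same for all rectangles.

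So at most $|c_C\cdot c'|\lesssim1$ rectangles have $c_0\cdot c'\ne0$. For each of the others, $c_0$ is a non-zero multiple of the primitive class parallel to $c'$. Since $\theta_0$ converges to an irrational number, this gives $f_0\gtrsim1$. The fluxes $f_0$ add up to $F_0<1$. Therefore $n\lesssim1$, a contradiction.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:chords}]
We claim that for large $T$ the component of $C$ in the moduli space is compact modulo translation. The area and the fluxes are constant on this component. By \cite{BEHWZ}, any sequence in it subconverges to a building of genus zero with one positive and one negative end. No plane can occur, since its area would be at least $1/\Lambda$. So the building is a chain of cylinders of positive area.

Let $C'$ be the top cylinder. Fluxes are integrals of the non-negative form $dy\wedge\nu$, so $F_i(C')\le F_i(C)<1$. Hence $C'$ misses $\gamma_0$ and $\gamma_1$.

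Suppose that the chain has more than one member, and let $P$ be the negative limit of $C'$. Its action lies strictly between the actions of the two ends of $C$. These differ by less than $\min(\tau_0,\tau_1)$, so $P$ covers neither $\gamma_0$ nor $\gamma_1$. Since $0<F_0(C')<1$, the curve $C'$ meets the tori around $\gamma_0$ in the class $c_C$. Thus $P$ is homologous to $-c_C$ in $M\setminus(\gamma_0\cup\gamma_1)$, contrary to Lemma \ref{lem:noorbit}.

So the limit is a single cylinder. It is not multiply covered, because $c_C$ is primitive. This proves the claim.

By Proposition \ref{prop:ech}(ii), $C$ projects to the interior of a Birkhoff section for $\lambda_T$. Hence $M\setminus(\gamma_0\cup\gamma_1)$ is the mapping torus of a diffeomorphism of the open annulus that preserves the orientation and the two ends. Its first homology is therefore generated by that of $\p N_0'$. Every periodic orbit in this complement crosses the section positively, so its class is non-zero.

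If $\lambda$ had a third periodic orbit, then by (B5) each $\lambda_T$ would have one of bounded period in a fixed non-zero class. This contradicts Lemma \ref{lem:noorbit}. So $\gamma_0$ and $\gamma_1$ are the only periodic orbits of $\lambda$. Both meet $L$, and their iterates give infinitely many chords.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Let $L$ be a component of $\Fix(\rho)$. A chord of $L$, followed by its reversed image under $\rho$, is a symmetric periodic orbit. Each simple symmetric periodic orbit meets $\Fix(\rho)$ in exactly two points. So if there are finitely many symmetric periodic orbits, then $L$ has finitely many geometrically distinct chords. By Theorem \ref{thm:chords} there are exactly two periodic orbits. Both meet $L$, so both are symmetric.
\end{proof}

\end{document}
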